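\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\pr}{{\rm pr}}

\begin{document}

\title{Hurwitz curves with all their automorphisms defined over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hurwitz's bound is sharp over the rational numbers: for infinitely many $g$ there is a curve of genus $g$ over $\QQ$ with $84(g-1)$ automorphisms, all defined over $\QQ$. The automorphism groups are the simple groups $PSp_N(p^2)$, where $N$ is fixed and $p$ is any sufficiently large prime congruent to $\pm 2$ mod~$(5)$. More generally, every curve over a subfield $k$ of $\CC$ has geometrically connected Galois coverings over $k$ with groups of this form and with any prescribed ramification which is hyperbolic and defined over $k$.
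\end{abstract}

\maketitle


\section{Introduction}\label{intro}

By a theorem of Hurwitz~\cite{Hur}, a curve of genus $g\ge 2$ in characteristic $0$ has at most $84(g-1)$ automorphisms. (Algebraic curves in this paper are smooth, projective and geometrically connected.) Over $\CC$ the curves attaining this bound, the {\em Hurwitz curves}, correspond to the proper normal subgroups of finite index in the triangle group $\Gamma(2,3,7)$. Macbeath showed in~\cite{Mac61} that there are infinitely many of them, by taking abelian coverings of Klein's quartic, and in~\cite{Mac69} he found those with automorphism group $PSL_2(q)$. The frequency of their genera was determined by Larsen~\cite{Lar}.

If $\cS$ is a curve over a field $k$, let ${\rm Aut}_k\,\cS$ denote the group of its automorphisms defined over $k$. We are concerned with whether the bound $|{\rm Aut}_k\,\cS|\le 84(g-1)$ remains sharp when $k=\QQ$. This is a case of the regular inverse Galois problem in which the ramification is prescribed and the group is not: one asks for regular Galois extensions of $\QQ(t)$ with three branch points, of indices $2$, $3$ and $7$.

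It is not enough for a Hurwitz curve to have a model over $\QQ$. If its automorphisms are all defined over $\QQ$, then by the branch cycle argument~\cite[Lemma~2.8]{Vol} the canonical generator of order $7$ is conjugate to all its non-identity powers, and the same holds in every quotient group. This rules out Klein's quartic, all of Macbeath's curves, and every Hurwitz curve whose group maps onto one of theirs. Fields of definition for the examples with group $PSL_2(q)$ have been studied by Streit~\cite{Str} and by Clark and Voight~\cite{CV}, while Kucharczyk~\cite{Kuc} has shown that the absolute Galois group of $\QQ$ acts faithfully on the set of all Hurwitz curves. Some classical curves do have large groups of rational automorphisms: Bring's curve of genus $4$, for instance, has $120=40(g-1)$. However, we have not found in the literature any example with $84(g-1)$. We will prove that there are infinitely many.

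\begin{theo}\label{hurwitzthm}
There is an even integer $N$ such that, for every sufficiently large prime $p\equiv\pm 2$ {\rm mod}~$(5)$, there is a curve $\cS$ over $\QQ$ of genus $g\ge 2$ with
\[{\rm Aut}_{\QQ}\,\cS\cong PSp_N(p^2)\quad\hbox{and}\quad |{\rm Aut}_{\QQ}\,\cS|=84(g-1).\]
\end{theo}

Since $N$ is fixed, these genera are bounded by a power of $p$. Hence there is a constant $\epsilon>0$ such that, for all large $x$, the bound is attained over $\QQ$ for at least $x^{\epsilon}$ genera $g\le x$; the corresponding exponent over $\CC$ is $1/3$~\cite{Lar}. The products $\cS\times\cS$ show that Xiao's bound $42^2K^2$ for minimal surfaces of general type~\cite{Xia} is also attained infinitely often over $\QQ$.

The proof uses no special property of $\Gamma(2,3,7)$. Let $k$ be a subfield of $\CC$, with algebraic closure $\overline k\subseteq\CC$, and let $\cC$ be a curve of genus $\gamma\ge 0$ over $k$. A {\em hyperbolic ramification datum\/} on $\cC$ consists of distinct points $P_1,\ldots,P_r\in\cC(\overline k)$ and integers $m_1,\ldots,m_r\ge 2$, such that ${\rm Gal}(\overline k/k)$ permutes the pairs $(P_i,m_i)$ and
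\[2\gamma-2+\sum_{i=1}^r\left(1-\frac{1}{m_i}\right)>0.\]
We allow $r=0$, and we do not assume that $\cC$ has a $k$-rational point.

\begin{theo}\label{generalthm}
For each hyperbolic ramification datum on $\cC$ there is an even integer $N$ with the following property. For every sufficiently large prime $p\equiv\pm 2$ {\rm mod}~$(5)$ there are a curve $\cS$ over $k$ and a subgroup $G\cong PSp_N(p^2)$ of ${\rm Aut}_k\,\cS$ such that $\cS/G\cong\cC$ over $k$, and the covering $\cS\to\cC$ has ramification index $m_i$ over each $P_i$ and is unramified elsewhere.
\end{theo}

The groups $G$ arise from the mod~$(p)$ homology of a covering $\cY\to\cX$ branched at one moving point, where $\cX$ is a suitable covering of $\cC$. Families of this kind go back to Kodaira and Parshin. Normally they exist only after the base has been replaced with a finite covering, which would be of no use here. We avoid this by building $\cY$ from an extraspecial $2$-group attached to an invariant theta characteristic of $\cX$. Heisenberg groups have been used in related monodromy problems by Katzarkov, Pantev and Simpson~\cite{KPS}, by Causin and Polizzi~\cite{CP} and, closest to our situation, by Salter and Tshishiku~\cite{ST}. Finite simple quotients of surface groups which are invariant under the mapping class group were obtained in a different way by Funar and Lochak~\cite{FL}; we need invariance under the Galois group, which moreover must act by inner automorphisms.

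After some preliminaries in Section~\ref{prelim}, we prove in Section~\ref{homology} that the monodromy on a component of the homology of $\cY$ is Zariski dense. We use lifted Dehn twists and the Reidemeister pairing, as in the work of Looijenga~\cite{Loo}, of Grunewald, Larsen, Lubotzky and Malestein~\cite{GLLM} and in~\cite{ST}; see also Lawrence and Venkatesh~\cite{LV}. The general density theorem of Landesman, Litt and Sawin~\cite{LLS} requires the genus of $\cX$ to be large compared with the degree of the representation, whereas our degrees are exponential in the genus, so we give a direct proof. The covering $\cY$ is constructed in Section~\ref{covering}, and in Section~\ref{modp} we reduce mod~$(p)$. At that stage the Galois group still acts by symplectic similitudes, with multipliers in $\FF_p^*$. In Section~\ref{mainproof} we remove this obstruction by applying the construction a second time, with coefficients in $\QQ(\sqrt 5)$, so that the multipliers become squares. This last device was used by Mestre~\cite{Mes} for the groups $PSL_2(p^2)$.


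\section{Preliminaries}\label{prelim}

We fix $k$, $\cC$ and a hyperbolic ramification datum. The profinite completion of a group $K$ is denoted by $\widehat K$.

\subsection{Fundamental groups}\label{fund}

Let $\Gamma$ be the Fuchsian group of signature $(\gamma;m_1,\ldots,m_r)$ uniformising $\cC$ with the given branching. Let $\Omega$ be the maximal algebraic extension of $\overline k(\cC)$ which has ramification indices dividing $m_i$ over each $P_i$ and is unramified elsewhere. It is Galois over $k(\cC)$, and by the Riemann Existence Theorem the group $\Pi:={\rm Gal}(\Omega/k(\cC))$ fits into an exact sequence
\[1\to\widehat\Gamma\to\Pi\to{\rm Gal}(\overline k/k)\to 1.\]

\begin{lemma}\label{criterion}
Let $\Theta:\Pi\to G$ be a continuous homomorphism to a finite group, such that $\Theta(\Gamma)=G$ and $\Gamma\cap\ker\Theta$ is torsion-free. Then there is a curve $\cS$ over $k$ with $G\le{\rm Aut}_k\,\cS$ and $\cS/G\cong\cC$, such that $\cS\to\cC$ has exactly the prescribed ramification.
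\end{lemma}

\noindent{\sl Proof.} The fixed field of $\ker\Theta$ is Galois over $k(\cC)$ with group $G$. It is linearly disjoint from $\overline k(\cC)$ because $\Theta(\widehat\Gamma)=G$, so it is the function field of a curve over $k$. The inertia groups are conjugate to the images of the maximal finite cyclic subgroups of $\Gamma$, and $\Theta$ is injective on these. \hfill$\square$

\medskip

We call a subgroup $K\le\Gamma$ {\em stable\/} if it is torsion-free, of finite index, and $\widehat K$ is normal in $\Pi$. For example, the intersection of all subgroups of index at most $j$ in $\Gamma$ is stable when $j$ is large. If $K$ is stable then so is the subgroup $K'K^n$ generated by its commutators and $n$th powers. A stable subgroup $K$ corresponds to a curve $\cX$ over $\overline k$, with Riemann surface ${\mathbb H}/K$ (also denoted by $\cX$), and $\Pi/\widehat K$ acts faithfully on $\cX$ by semilinear automorphisms.

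\subsection{A moving point}\label{moving}

Let $K$ be stable, let $x\in\cX$, and let $F=\pi_1(\cX\setminus\{x\})$, with $c\in F$ represented by a small loop around $x$. Let $\cX^{\circ}$ be the complement of the diagonal in $\cX\times\cX$. Projection onto the second factor gives an exact sequence
\[1\to F\to\pi_1(\cX^{\circ})\to K\to 1,\]
in which the outer action of $K$ on $F$ is by the {\em point-pushing\/} mapping classes. These form a normal subgroup of the mapping class group of $(\cX,x)$; see~\cite[\S4.2]{FM}. The sequence remains exact after profinite completion, since $F$ is finitely generated and $\widehat F$ has trivial centre~\cite{And}.

The group $\Pi/\widehat K$ acts diagonally on $\cX^{\circ}$. Let $\Delta$ be the group of all lifts of its elements to the universal pro-\'etale covering of $\cX^{\circ}$. This is a profinite group, namely the Galois group of that covering over the fixed field of $\Pi/\widehat K$ in $\overline k(\cX^{\circ})$. The two projections $\cX^{\circ}\to\cX$ induce epimorphisms $\pr_1,\pr_2:\Delta\to\Pi$, with the following properties:
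\begin{itemize}
\item[(a)] $\ker\pr_2=\widehat F$;
\item[(b)] $\pr_1$ restricts to the natural epimorphism $F\to K$;
\item[(c)] the closed normal subgroup of $\widehat F$ generated by $c^2$ is normal in $\Delta$.
\end{itemize}
Here (c) holds because $\Delta$ permutes the inertia groups of the diagonal, and these are the conjugates in $\widehat F$ of the closure of $\langle c\rangle$.

\subsection{Strong approximation}\label{strong}

We will use the following theorem, due to Matthews, Vaserstein and Weisfeiler and to Nori~\cite{MVW, Wei, Nor}. Let $\mathbf G$ be a connected, simply connected, semisimple algebraic group over $\QQ$, and let $\Lambda\le{\mathbf G}(\QQ)$ be finitely generated and Zariski dense. Then for all but finitely many primes $p$, reduction mod~$(p)$ maps $\Lambda$ onto ${\mathbf G}(\FF_p)$.


\section{Homology of branched coverings}\label{homology}

This section is purely topological. Let $\cX$ be a closed oriented surface of genus $g\ge 2$, with $x$ and $F$ as above, and let $\phi:F\to Q$ be an epimorphism onto a finite group with a central involution $z$. Let $\cY\to\cX$ be the corresponding regular covering of closed surfaces, branched over $x$. Let $E$ be a totally real number field, and let $U$ be an $EQ$-module of dimension $d$. We make three assumptions:
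\begin{itemize}
\item[(H1)] $z$ acts on $U$ as $-1$, and the image of $Q$ spans ${\rm End}_E\,U$ over $\QQ$;
\item[(H2)] $\cX$ contains a closed disc $\Sigma_0$ around $x$ and one-holed tori $\Sigma_1,\ldots,\Sigma_6$, all mutually disjoint, such that $\phi$ sends each boundary $\partial\Sigma_i$ to $z$;
\item[(H3)] each point-pushing map has a lift to $\cY$ which commutes with $Q$.
\end{itemize}
Lifts which commute with $Q$ will be called {\em equivariant}.

Choose a positive definite $Q$-invariant symmetric bilinear form $\beta$ on $U$. The product of $\beta$ with the intersection form makes
\[W:=(H_1(\cY;\QQ)\otimes_{\QQ}U)^Q\]
a symplectic vector space over $E$. Since $z$ acts as $-1$ on $U$ and fixes the points over $x$, we can identify $W$ with the twisted homology group $H_1(\cX\setminus\{x\};U)$. The other twisted homology groups vanish, so
\[N:=\dim_EW=(2g-1)d.\]
Let $\mathbf G={\rm Res}_{E/\QQ}\,Sp(W)$. This group is connected, simply connected and semisimple, and its Lie algebra $\fg$ is simple over $\QQ$. Let $\Lambda\le{\mathbf G}(\QQ)$ be the group induced by all the equivariant lifts of point-pushing maps. It is finitely generated, since the lifts of a given map differ by central elements of $Q$.

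\begin{prop}\label{density}
The group $\Lambda$ is Zariski dense in $\mathbf G$.
\end{prop}

For the proof it is convenient to use a second description of $\mathbf G$. By (H1) the algebra $R:={\rm End}_E\,U$ is a simple factor $e\QQ Q$ of the group algebra, where $e$ is a central idempotent. Because of $\beta$, it is invariant under the involution $r\mapsto\overline r$ which inverts the elements of $Q$. The left $R$-module $M:=eH_1(\cY;\QQ)$ carries the Reidemeister pairing
\[\langle y,v\rangle=\sum_{h\in Q}(y\cdot hv)\,h\in R,\]
where the dot denotes the intersection number. This pairing is non-degenerate, and satisfies $\langle ry,sv\rangle=r\langle y,v\rangle\overline s$ and $\langle v,y\rangle=-\overline{\langle y,v\rangle}$. The natural isomorphism ${\rm End}_R\,M\to{\rm End}_E\,W$ respects adjoints, so $\mathbf G$ is the isometry group of $M$, and $\fg$ consists of the skew-adjoint endomorphisms of $M$.

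For $v,v'\in M$ define $T(v,v')\in\fg$ by
\[T(v,v'):y\mapsto\langle y,v\rangle v'+\langle y,v'\rangle v.\]
These elements span $\fg$, since the maps $y\mapsto\langle y,v\rangle v'$ span ${\rm End}_R\,M$. They are symmetric and $\QQ$-bilinear in $v$ and $v'$, and for $r\in R$ and $X\in\fg$ we have
\begin{equation}\label{rules}
T(rv,v')=T(v,\overline rv'),\qquad [X,T(v,v')]=T(Xv,v')+T(v,Xv').
\end{equation}

Let ${\mathbf M}\le\mathbf G$ be the Zariski closure of the group induced by all equivariant lifts of orientation-preserving homeomorphisms of $(\cX,x)$, and let $\fm\subseteq\fg$ be its Lie algebra. We first find some elements of $\fm$.

\begin{lemma}\label{arcs}
There is an orthogonal decomposition $M=(R\otimes_{\QQ}L)\oplus M_0$, where $L$ is a $6$-dimensional $\QQ$-subspace on which the pairing is a $\QQ$-valued symplectic form, such that $\fm$ contains
\begin{itemize}
\item[{\rm(a)}] the elements $T(a,b)$ for all $a,b\in L$;
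\item[{\rm(b)}] a family of elements $T(v,v)$ with $v=u+hu'+w$, where $u,u'\in L$, $\langle u,u'\rangle\ne 0$, $h\in Q$ and $w\in M_0$. The elements $h$ which occur generate the $\QQ$-algebra $R$, and the elements $w$ which occur generate the $R$-module $M_0$.
\end{itemize}
\end{lemma}

\noindent{\sl Proof.} Join $\Sigma_0,\ldots,\Sigma_6$ by a chain of six disjoint arcs, and let $\Sigma_7$ be the complement of an open regular neighbourhood of the union. Its boundary has monodromy $z^7=z$. Removing the interiors of $\Sigma_0,\ldots,\Sigma_7$ from $\cX$ leaves a sphere $\Sigma_*$ with eight holes.

Let $\cB\subset\cY$ be the inverse image of $\partial\Sigma_*$. Each circle in $\cB$ is rotated by $z$, so $e$ annihilates the homology of $\cB$. Hence $M=eH_1(\cY,\cB;\QQ)$, and every path in $\cY$ with its ends in $\cB$ has a class in $M$, additive under concatenation. For the same reason, $M$ is the orthogonal direct sum of the $e$-components of the first homology groups of the inverse images of $\Sigma_*$ and of $\Sigma_1,\ldots,\Sigma_7$. Let $M_0$ be the sum of the last seven of these.

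Let $\cZ$ be a component of the inverse image of $\Sigma_*$. Its stabiliser in $Q$ is $\langle z\rangle$, and capping off its boundary gives a double covering of the sphere branched over eight points, of genus $3$. Thus $L:=eH_1(\cZ;\QQ)$ has dimension $6$, the pairing on $L$ is a non-zero rational multiple of the intersection form of this surface of genus $3$, and the summand of $M$ corresponding to $\Sigma_*$ is $R\otimes L$. A simple arc in $\Sigma_*$ joining two different boundary circles has a lift in $\cZ$, with class in $L$. As usual for a hyperelliptic surface, two disjoint such arcs give orthogonal classes if they meet no common boundary circle, and non-orthogonal classes if they meet exactly one.

Now let $\alpha$ be any simple arc in $\cX\setminus\{x\}$ from $\partial\Sigma_i$ to $\partial\Sigma_j$, where $i\ne j$, with its interior disjoint from $\Sigma_i\cup\Sigma_j$. Let $v\in M$ be the class of a lift of $\alpha$. The boundary $\delta$ of a regular neighbourhood of $\Sigma_i\cup\alpha\cup\Sigma_j$ is a simple closed curve with monodromy $z^2=1$, and it has a lift with class $\pm(1-z)v=\pm 2v$. The product of the Dehn twists about all the lifts of $\delta$ is an equivariant lift of the Dehn twist about $\delta$. It acts on $M$ as the unipotent transformation
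\begin{equation}\label{twist}
y\mapsto y\pm\langle y,2v\rangle 2v=y\pm 2T(v,v)y,
\end{equation}
so $T(v,v)\in\fm$.

(a) A chain of six arcs in $\Sigma_*$ gives $u_1,\ldots,u_6\in L$ with $T(u_i,u_i)\in\fm$, and with $\langle u_i,u_j\rangle\ne 0$ if and only if $|i-j|=1$. Their Gram matrix is non-singular, so they form a basis of $L$. For $i<j$, equation~(\ref{rules}) shows that $[T(u_j,u_j),T(u_i,u_{j-1})]$ is a non-zero multiple of $T(u_i,u_j)$. By induction on $j-i$, each $T(u_i,u_j)$ lies in $\fm$.

(b) Cut each $\Sigma_l$ ($1\le l\le 7$) into a disc along disjoint simple arcs with their ends on $\partial\Sigma_l$. Take any one of these arcs, and extend it at its two ends by disjoint arcs in $\Sigma_*$ leading to $\partial\Sigma_i$ and $\partial\Sigma_j$, where $i$, $j$ and $l$ are distinct. This gives an arc $\alpha$ as above. A lift of $\alpha$ starting in $\cZ$ has class $u+w+hu'$, where $u,u'\in L$ come from the two extensions, $w\in M_0$ comes from the original arc, and $h\cZ$ is the translate of $\cZ$ in which the lift ends. The two extensions meet just one common boundary circle, so $\langle u,u'\rangle\ne 0$.

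The connected surface $\cY$ is obtained from the translates of $\cZ$ by attaching the lifts of the cutting arcs, and then some discs. Hence the elements $h$, together with $z$, generate $Q$, and the translates of the classes $w$ span $M_0$. Since $z=-1$ in $R$, this proves (b). \hfill$\square$

\begin{lemma}\label{liealg}
We have $\fm=\fg$.
\end{lemma}

\noindent{\sl Proof.} Define $\QQ$-subspaces
\begin{align*}
R_1&=\{r\in R\mid T(a,rb)\in\fm\hbox{ for all }a,b\in L\hbox{ with }\langle a,b\rangle=0\},\\
M_1&=\{w\in M_0\mid T(a,w)\in\fm\hbox{ for all }a\in L\}.
\end{align*}
By Lemma~\ref{arcs}(a) we have $1\in R_1$, and $\mathbf M$ contains $Sp(L)$, acting trivially on $M_0$. Let $u+hu'+w$ be as in Lemma~\ref{arcs}(b), and let $\kappa=\langle u,u'\rangle$. Since $T(hu',hu')=T(u',u')$, expanding $T(v,v)$ gives
\begin{equation}\label{expand}
T(u,hu')+T(u,w)+T(hu',w)+\tfrac12T(w,w)\in\fm.
\end{equation}
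Conjugating by $Sp(L)$, we see that~(\ref{expand}) holds, with the same $h$ and $w$, for every pair $u,u'\in L$ with $\langle u,u'\rangle=\kappa$. Given orthogonal elements $a,b\in L$ with $b\ne 0$, choose $u$ with $\langle u,b\rangle=\kappa$, and compare the pairs $(u,b)$ and $(u+a,b)$. This gives $T(a,hb)+T(a,w)\in\fm$. The same is true with $-b$ in place of $b$, so both terms lie in $\fm$. Thus $h\in R_1$ and $w\in M_1$.

Let $a,b\in L$ be orthogonal. Since $\dim L=6$ there are $f,f'\in L$, orthogonal to $a$ and $b$, with $\langle f',f\rangle=1$. For $r,s\in R$ and $w\in M_0$, equation~(\ref{rules}) gives
\[[T(f,rb),T(a,sf')]=T(a,srb),\qquad [T(f,w),T(a,sf')]=T(a,sw).\]
It follows that $R_1$ is a subalgebra and that $R_1M_1\subseteq M_1$. By Lemma~\ref{arcs}(b) we therefore have $R_1=R$ and $M_1=M_0$. Using~(\ref{rules}) again, we deduce that
\begin{equation}\label{nilrad}
T(ra,v)\in\fm\quad\hbox{whenever $r\in R$, $a\in L$, $v\in M$ and $\langle v,a\rangle=0$.}
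\end{equation}

Finally, choose $a,a'\in L$ with $\langle a,a'\rangle=1$. Grade $M$ by giving $Ra$, $Ra'$ and the orthogonal complement of their sum the degrees $1$, $-1$ and $0$. This grades $\fg$, with $\deg T(v,v')=\deg v+\deg v'$. By~(\ref{nilrad}), $\fm$ contains all the homogeneous components of non-zero degree. The subalgebra they generate is normalised by the component of degree $0$, so it is a non-zero ideal of the simple algebra $\fg$. \hfill$\square$

\medskip

\noindent{\sl Proof of Proposition~\ref{density}.} By Lemma~\ref{liealg} we have ${\mathbf M}={\mathbf G}$. Since the point-pushing classes form a normal subgroup of the mapping class group, the Zariski closure of $\Lambda$ is a normal subgroup of $\mathbf G$, defined over $\QQ$. As $\fg$ is simple, it is sufficient to show that $\Lambda$ is infinite.

Let $\alpha$ be an arc in $\Sigma_*$ from $\partial\Sigma_0$ to $\partial\Sigma_1$, with $\delta$ and $v\in L\setminus\{0\}$ as in the proof of Lemma~\ref{arcs}. Push $x$ along $\alpha$, around $\Sigma_1$ and back. The result is the product of Dehn twists, in opposite senses, about $\delta$ and $\partial\Sigma_1$~\cite[Fact~4.7]{FM}. The square of the twist about $\partial\Sigma_1$ lifts equivariantly to a product of twists about circles in $\cB$, and this acts trivially on $M$. Hence $\Lambda$ contains the square of the non-identity unipotent transformation~(\ref{twist}). \hfill$\square$


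\section{An invariant covering}\label{covering}

We return to the notation of Section~\ref{prelim}. In this section and the next, $E$ is $\QQ$ or $\QQ(\sqrt 5)$, and we suppose that we are given a stable subgroup $K_0$ and a continuous representation $\tau:\Pi\to GL(V)$ over $E$, with finite image, such that
\begin{equation}\label{input}
\hbox{$H:=\tau(K_0)$ is perfect, and spans ${\rm End}_E\,V$ over $\QQ$.}
\end{equation}
For example, $\tau$ could be the trivial representation on $V=E=\QQ$.

Let $K_0$ correspond to a curve $\cX_0$ of genus $g_0\ge 2$. The stable subgroup $K:=K_0'K_0^n$ corresponds to an unbranched covering $\cX\to\cX_0$ with group $C_n^{2g_0}$, of genus
\[g=1+n^{2g_0}(g_0-1).\]
We choose $n$ to be even, and so large that $g>6|H|$. Then $g$ is odd, and $\tau(K)=H$ since $H$ is perfect. Moreover, $\cX$ is not hyperelliptic, since it admits $C_2^4$ whereas $PGL_2(\CC)$ has no subgroup $C_2^3$.

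\begin{lemma}\label{theta}
There is a $\Pi$-invariant quadratic form $q$ on $A:=H_1(\cX;\FF_2)$, with Arf invariant $0$, whose associated bilinear form is the intersection form.
\end{lemma}

\noindent{\sl Proof.} The kernel of ${\rm Pic}\,\cX_0\to{\rm Pic}\,\cX$ is the $n$-torsion subgroup. Since $n$ is even, all the theta characteristics $\theta_0$ of $\cX_0$ pull back to the same theta characteristic $\theta$ of $\cX$, which is therefore $\Pi$-invariant. We have
\[h^0(\theta)=\sum_{\eta}h^0(\theta_0\otimes\eta),\]
where $\eta$ ranges over the $n$-torsion line bundles on $\cX_0$. By Serre duality and the Riemann--Roch Theorem, $\eta$ and $\eta^{-1}$ contribute equally. Thus $h^0(\theta)$ has the same parity as the number $2^{g_0-1}(2^{g_0}-1)$ of odd theta characteristics of $\cX_0$, so it is even.

Identify $A$ with the $2$-torsion subgroup of ${\rm Pic}\,\cX$. By the Riemann--Mumford relation~\cite{Mum}, the function $q(\eta)=h^0(\theta\otimes\eta)+h^0(\theta)$ mod~$(2)$ is a quadratic form with the required bilinear form, and its Arf invariant is $h^0(\theta)$ mod~$(2)$. \hfill$\square$

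\medskip

Let $D$ be the extraspecial group of order $2^{1+2g}$ determined by $q$. It has centre $\langle z\rangle\cong C_2$ and quotient $D/\langle z\rangle=A$, with squares given by $q$ and commutators by the intersection form. Every automorphism of $A$ preserving $q$ lifts to $D$, and the automorphisms of $D$ acting trivially on $A$ are the inner ones. Since the Arf invariant is $0$, $D$ is a central product of $g$ dihedral groups of order $8$. Its unique faithful irreducible complex representation, of degree $2^g$, is therefore realised on a rational vector space $S$.

Let $x$, $F$, $c$ and $\Delta$ be as in \S\ref{moving}. Since $F$ is free, the natural map $F\to A$ lifts to a homomorphism $\phi_1:F\to D$, which is onto because $z$ is a commutator. Let $\phi_2:F\to H$ be the restriction of $\tau\circ\pr_1$, and define
\[Q=D\times H,\qquad \phi=(\phi_1,\phi_2):F\to Q,\qquad U=S\otimes_{\QQ}V.\]
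A $2$-group and a perfect group have no non-trivial common quotient, so $\phi$ is onto. We use the same letters for the extensions of these homomorphisms to $\widehat F$.

\begin{lemma}\label{invariant}
{\rm(a)} The kernels of $\phi_1$ and $\phi_2$ in $\widehat F$ are normal in $\Delta$.

\smallskip

\noindent{\rm(b)} The epimorphism $\phi$ and the module $U$ satisfy {\rm(H1)}, {\rm(H2)} and {\rm(H3)}.
\end{lemma}

\noindent{\sl Proof.} (a) This is clear for $\phi_2$, which is the restriction of a homomorphism defined on $\Delta$. An element $\xi\in\Delta$ acts on $A$ as $\pr_1(\xi)$ does, so it preserves $q$, and this action lifts to some $\omega\in{\rm Aut}\,D$. The homomorphisms $f\mapsto\phi_1(\xi f\xi^{-1})$ and $\omega\circ\phi_1$ differ by a homomorphism $\widehat F\to\langle z\rangle$. This factors through $A$, so it can be absorbed by composing $\omega$ with an inner automorphism. Thus $\xi$ normalises $\ker\phi_1$.

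(b) Condition (H1) follows from~(\ref{input}) and the absolute irreducibility of $S$.

For (H2), note first that $c$ is a product of $g$ commutators of loops with intersection number $\pm 1$, so $\phi(c)=z^g=z$. Since $g>6|H|$, we can find six disjoint subsurfaces of $\cX\setminus\Sigma_0$, each of genus $|H|$ and with one boundary component. Each contains $2|H|$ simple loops through a common point, any two of which cross there and meet nowhere else: in a $4|H|$-gon with opposite sides identified, join the midpoints of opposite sides. Two of these loops have the same image in $H$. A regular neighbourhood of their union is a one-holed torus, and its boundary, being their commutator, has image $z$ in $D$ and $1$ in $H$.

For (H3), lift a given element of $K$, through $\pr_2$, to $\xi\in\pi_1(\cX^{\circ})$. Since $\pr_1(\xi)\in K$, the element $\xi$ acts trivially on $A$, and induces inner automorphisms of $D$ and $H$. After multiplying $\xi$ by an element of $F$ we may assume that it acts trivially on $Q$. It then determines an equivariant lift of the corresponding point-pushing map. \hfill$\square$


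\section{Reduction mod $(p)$}\label{modp}

Let $\cY$, $W$, $N$ and $\Lambda$ be the objects associated in Section~\ref{homology} with this choice of $\phi$ and $U$, and let $\cO$ be the ring of integers of $E$. For primes not dividing $|Q|$ the decomposition of the homology of $\cY$ under $Q$ can be reduced mod~$(p)$, and its character can be found by counting fixed points (compare~\cite[\S4]{IJR}). We use both facts in the following proof.

\begin{prop}\label{step}
For every sufficiently large prime $p$ such that $\FF:=\cO/p\cO$ is a field, there is a continuous homomorphism $\Theta_p:\Pi\to PGSp_N(\FF)$ such that
\begin{itemize}
\item[{\rm(a)}] each element of $\Theta_p(\Pi)$ is represented by a similitude with multiplier in $\FF_p^*$;
\item[{\rm(b)}] $\Theta_p(K)=PSp_N(\FF)$;
\item[{\rm(c)}] $\Gamma\cap\ker\Theta_p$ is torsion-free.
\end{itemize}
\end{prop}

\noindent{\sl Proof.} We take the form $\beta$ on $U$ to be the product of a $D$-invariant form on $S$ and a $\tau(\Pi)$-invariant form on $V$. By the uniqueness of $S$, each $\omega\in{\rm Aut}\,D$ is induced by conjugation by some $B_{\omega}\in GL(S)$, which we fix. By Schur's Lemma, $B_{\omega}$ multiplies the form on $S$ by a rational number. If $\xi\in\Delta$ induces $\omega$ on $D$, as in Lemma~\ref{invariant}(a), define
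\[C_{\xi}=B_{\omega}\otimes\tau(\pr_1(\xi))\in GL(U).\]
Conjugation by $C_{\xi}$ induces the same automorphism of $Q$ as $\xi$ does, and this property determines $C_{\xi}$ up to a scalar. There are only finitely many transformations $C_{\xi}$, and each multiplies $\beta$ by a rational number.

Choose a $Q$-invariant $\cO$-lattice $U_{\cO}$ in $U$. We take $p$ so large that it does not divide $|Q|$, and that $\beta$ and all the $C_{\xi}$ have non-singular reductions on $U_p:=U_{\cO}/pU_{\cO}$. Then
\[W_p:=(H_1(\cY;\FF_p)\otimes_{\FF_p}U_p)^Q\]
is a symplectic space of dimension $N$ over $\FF$. It is the reduction mod~$(p)$ of the $\Lambda$-invariant lattice $(H_1(\cY;{\mathbb Z})\otimes U_{\cO})^Q$ in $W$.

The profinite completion of $\pi_1(\cY)$ is the quotient of $\ker\phi\le\widehat F$ by the closed normal subgroup of $\widehat F$ generated by $c^2$. By Lemma~\ref{invariant}(a) and \S\ref{moving}(c), each $\xi\in\Delta$ acts on this group by conjugation, and hence induces an automorphism $\xi_*$ of $H_1(\cY;\FF_p)$. The second cohomology group of a profinite surface group, with coefficients in $\FF_p$, is $1$-dimensional, and the cup product is dual to the intersection form. Thus $\xi_*$ multiplies the intersection form by an element of $\FF_p^*$.

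The transformation $\xi_*\otimes C_{\xi}$ normalises the diagonal action of $Q$, so it restricts to an $\FF$-linear similitude of $W_p$ with multiplier in $\FF_p^*$. This defines a continuous homomorphism $\Delta\to PGSp_N(\FF)$. If $\xi\in\widehat F$ then $\xi_*\otimes C_{\xi}$ is a scalar multiple of the diagonal action of $\phi(\xi)$, which fixes $W_p$ pointwise. By \S\ref{moving}(a) our homomorphism therefore factors through $\pr_2$, giving $\Theta_p$ and proving (a).

(b) As in the proof of Lemma~\ref{invariant}(b), each element of $K$ has a lift $\xi\in\pi_1(\cX^{\circ})$ acting trivially on $Q$. Then $C_{\xi}$ is a scalar, and $\xi_*$ is induced by an equivariant lift of the point-pushing map. Different equivariant lifts differ by scalars on $W$. Hence $\Theta_p(K)$ is the projective image of the reduction of $\Lambda$. By Proposition~\ref{density} and \S\ref{strong}, this reduction is ${\mathbf G}(\FF_p)=Sp_N(\FF)$ for all large $p$.

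(c) There are only finitely many conjugacy classes of elements of prime order in $\Gamma$, so it is sufficient to show that a given such element $t$ lies in $\ker\Theta_p$ for only finitely many $p$. It induces an automorphism of $\cX$ of prime order, with a fixed point. Moving $x$ along a path, and transporting $\phi$ with it, replaces each $\Theta_p$ with an equivalent representation, so we may assume that $x$ is this fixed point. By Lemma~\ref{invariant}(a) the automorphism lifts to a homeomorphism $\tilde t$ of $\cY$, of finite order and normalising $Q$. This corresponds to some $\xi\in\Delta$ with $\pr_2(\xi)=t$, and $\Theta_p(t)$ is represented by the reduction of the transformation $\tilde t_*\otimes C_{\xi}$ of $W$.

Suppose that $\Theta_p(t)=1$ for infinitely many $p$. Then this transformation of $W$ is a scalar. Extend scalars from $E$ to $\mathbb R$, and rescale $C_{\xi}$ so that it is orthogonal. The pair $(\tilde t,C_{\xi})$ now defines an automorphism of finite order of the orthogonal local system with fibre $U\otimes_E\mathbb R$ on $\cX\setminus\{x\}$. It acts on the first homology group as a real scalar of finite order, so its trace there is $\pm(2g-1)d$. By the Lefschetz fixed-point formula this trace is, up to sign, a sum of traces of orthogonal $d\times d$ matrices, one for each fixed point of $t$ in $\cX\setminus\{x\}$. Hence $t$ has at least $2g$ fixed points in $\cX$.

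By the Riemann--Hurwitz formula, an automorphism of odd prime order has at most $g+2<2g$ fixed points, while an involution with quotient of genus $g'$ has $2g+2-4g'$. Thus $\cX$ is hyperelliptic, which is a contradiction. \hfill$\square$


\section{Proof of Theorems~\ref{hurwitzthm} and~\ref{generalthm}}\label{mainproof}

In order to use Proposition~\ref{step} with $E=\QQ(\sqrt 5)$ we need a suitable representation $\tau$. We obtain it from a degenerate principal series representation of a finite symplectic group.

\begin{lemma}\label{golden}
Let $\ell\equiv 1$ {\rm mod}~$(5)$ be prime, let $m\ge 2$ be even, and let $E=\QQ(\sqrt 5)$. Then $PGSp_m(\ell)$ has a representation on a non-zero vector space $V$ over $E$ such that the image of $PSp_m(\ell)$ spans ${\rm End}_E\,V$ over $\QQ$.
\end{lemma}

\noindent{\sl Proof.} Let $\zeta=e^{2\pi i/5}$, let $\psi$ be a character of $\FF_{\ell}^*$ of order $5$, and put $\psi(0)=0$. Write $(v,w)$ for the symplectic form on $\FF_{\ell}^m$. Let $\widetilde V$ be the space of functions $f:\FF_{\ell}^m\setminus\{0\}\to\QQ(\zeta)$ with $f(tv)=\psi(t)f(v)$ for all $t\in\FF_{\ell}^*$. Let a similitude $s$ with multiplier $\mu$ act by
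\[(sf)(v)=\psi(\mu)^3f(s^{-1}v).\]
A scalar $t$ has multiplier $t^2$, so it acts as $\psi(t)^5=1$. Thus $PGSp_m(\ell)$ acts on $\widetilde V$.

An endomorphism of $\widetilde V$ commuting with $Sp_m(\ell)$ is given by an invariant kernel $\kappa(v,w)$ satisfying $\kappa(tv,t'w)=\psi(t/t')\kappa(v,w)$. If $v$ and $w$ are linearly independent then, by Witt's Theorem, for each $t\in\FF_{\ell}^*$ some element of $Sp_m(\ell)$ sends them to $tv$ and $t^{-1}w$. Hence $\kappa(v,w)=\psi(t)^2\kappa(v,w)$, so $\kappa(v,w)=0$. Since $Sp_m(\ell)$ is transitive on non-zero vectors, the endomorphism is a scalar. Thus $PSp_m(\ell)$ is absolutely irreducible on $\widetilde V$.

Define a conjugate-linear transformation $I$ of $\widetilde V$ by
\[(If)(v)=\sum_w\psi((v,w))\overline{f(w)},\]
where $w$ ranges over representatives of the $1$-dimensional subspaces. Replacing $w$ with $sw$ gives $(Isf)(v)=\psi(\mu)^{-2}(If)(s^{-1}v)$, so $I$ commutes with each $s$. The sum $\sum_w\psi((v,w))\overline{\psi((w,u))}$ is $0$ if $u$ and $v$ are linearly independent, and $\ell^{m-1}$ if $u=v$, so $I^2=\ell^{m-1}$. The Jacobi sum $J=J(\psi,\psi)\in\QQ(\zeta)$ satisfies $J\overline J=\ell$, so $J^{1-m}I$ is a conjugate-linear involution commuting with $PGSp_m(\ell)$. Its fixed points form an invariant $E$-subspace $V$ with $V\otimes_E\QQ(\zeta)=\widetilde V$.

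By absolute irreducibility, $PSp_m(\ell)$ spans ${\rm End}_E\,V$ over $E$. If $\psi(t)=\zeta$ then a diagonalisable element of $Sp_m(\ell)$ with eigenvalues $t,t^{-1},1,\ldots,1$ has its trace on $V$ in $\zeta+\zeta^{-1}+{\mathbb Z}$. The sum of its conjugates therefore acts as an irrational scalar. Thus the span over $\QQ$ contains $E$, and is the whole of ${\rm End}_E\,V$. \hfill$\square$

\medskip

\noindent{\sl Proof of Theorem~\ref{generalthm}.} First apply Proposition~\ref{step} to any stable subgroup, with $\tau$ trivial and $V=E=\QQ$, and fix a sufficiently large prime $\ell\equiv 1$ mod~$(5)$. We obtain an even integer $m$, a stable subgroup $K_1$, and a continuous homomorphism $\Pi\to PGSp_m(\ell)$ mapping $K_1$ onto the perfect group $PSp_m(\ell)$. Its composition with the representation in Lemma~\ref{golden} is a representation $\tau$ of $\Pi$ over $E=\QQ(\sqrt 5)$ which satisfies~(\ref{input}), with $K_1$ in the role of $K_0$.

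Now apply Proposition~\ref{step} again, to $K_1$ and this representation $\tau$. The primes $p\equiv\pm 2$ mod~$(5)$ are inert in $E$, so for all large such $p$ we obtain homomorphisms $\Theta_p:\Pi\to PGSp_N(p^2)$, with $N$ independent of $p$. Every element of $\FF_p^*$ is a square in $\FF_{p^2}$, and a similitude whose multiplier is a square is a scalar multiple of an isometry. By Proposition~\ref{step}(a) and (b) it follows that
\[\Theta_p(\Pi)=\Theta_p(\Gamma)=PSp_N(p^2).\]
By Proposition~\ref{step}(c) we may apply Lemma~\ref{criterion}, which gives the required curve. \hfill$\square$

\medskip

\noindent{\sl Proof of Theorem~\ref{hurwitzthm}.} In Theorem~\ref{generalthm} take $k=\QQ$ and $\cC={\mathbb P}^1$, with indices $2$, $3$ and $7$ at $0$, $1$ and $\infty$. The Riemann--Hurwitz formula gives $|G|=84(g-1)$, where $g$ is the genus of $\cS$. By Hurwitz's bound $\cS$ has no other automorphisms, even over $\CC$. \hfill$\square$


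\section{Closing remarks}

The curves in Theorem~\ref{hurwitzthm} have no real points, and this is unavoidable. A real curve with real points corresponds to a bordered Klein surface, so by a theorem of May~\cite{May} it has at most $12(g-1)$ real automorphisms. Our method gives no control over the fibres of $\cS\to\cC$ above rational points, and it does not decide whether this smaller bound is attained infinitely often over $\QQ$ by curves which have a rational point.

The integer $N$ produced by the proof is very large, and we have not made either $N$ or the lower bound on $p$ explicit. It would be interesting to know the least genus of a Hurwitz curve with all its automorphisms defined over $\QQ$. Since the quotient of such a curve by a proper normal subgroup is another one, its automorphism group must be simple.


\begin{thebibliography}{99}

\bibitem{And} M.~P.~Anderson, Exactness properties of profinite completion functors, {\sl Topology\/} 13 (1974), 229--239.

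\bibitem{CP} A.~Causin and F.~Polizzi, Surface braid groups, finite Heisenberg covers and double Kodaira fibrations, arXiv:1905.03170.

\bibitem{CV} P.~L.~Clark and J.~Voight, Algebraic curves uniformized by congruence subgroups of triangle groups, {\sl Trans. Amer. Math. Soc.} 371 (2019), 33--82.

\bibitem{FM} B.~Farb and D.~Margalit, {\sl A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{FL} L.~Funar and P.~Lochak, Profinite completions of Burnside-type quotients of surface groups, {\sl Comm. Math. Phys.} 360 (2018), 1061--1082.

\bibitem{GLLM} F.~Grunewald, M.~Larsen, A.~Lubotzky and J.~Malestein, Arithmetic quotients of the mapping class group, {\sl Geom. Funct. Anal.} 25 (2015), 1493--1542.

\bibitem{Hur} A.~Hurwitz, \"Uber algebraische Gebilde mit eindeutigen Transformationen in sich, {\sl Math. Ann.} 41 (1893), 403--442.

\bibitem{IJR} M.~Izquierdo, G.~A.~Jones and S.~Reyes-Carocca, Groups of automorphisms of Riemann surfaces and maps of genus $p+1$ where $p$ is prime, {\sl Ann. Fenn. Math.} 46 (2021), 839--867.

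\bibitem{KPS} L.~Katzarkov, T.~Pantev and C.~Simpson, Density of monodromy actions on non-abelian cohomology, {\sl Adv. Math.} 179 (2003), 155--204.

\bibitem{Kuc} R.~A.~Kucharczyk, The Galois action on Hurwitz curves, arXiv:1401.6471.

\bibitem{LLS} A.~Landesman, D.~Litt and W.~Sawin, Big monodromy for higher Prym representations, arXiv:2401.13906.

\bibitem{Lar} M.~Larsen, How often is $84(g-1)$ achieved?, {\sl Israel J. Math.} 126 (2001), 1--16.

\bibitem{LV} B.~Lawrence and A.~Venkatesh, Diophantine problems and $p$-adic period mappings, {\sl Invent. Math.} 221 (2020), 893--999.

\bibitem{Loo} E.~Looijenga, Prym representations of mapping class groups, {\sl Geom. Dedicata\/} 64 (1997), 69--83.

\bibitem{Mac61} A.~M.~Macbeath, On a theorem of Hurwitz, {\sl Proc. Glasgow Math. Assoc.} 5 (1961), 90--96.

\bibitem{Mac69} A.~M.~Macbeath, Generators of the linear fractional groups, {\sl Proc. Sympos. Pure Math.} 12 (1969), 14--32.

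\bibitem{MVW} C.~R.~Matthews, L.~N.~Vaserstein and B.~Weisfeiler, Congruence properties of Zariski-dense subgroups I, {\sl Proc. London Math. Soc.} (3) 48 (1984), 514--532.

\bibitem{May} C.~L.~May, Automorphisms of compact Klein surfaces with boundary, {\sl Pacific J. Math.} 59 (1975), 199--210.

\bibitem{Mes} J.-F.~Mestre, Courbes hyperelliptiques \`a multiplications r\'eelles, {\sl C. R. Acad. Sci. Paris S\'er. I Math.} 307 (1988), 721--724.

\bibitem{Mum} D.~Mumford, Theta characteristics of an algebraic curve, {\sl Ann. Sci. \'Ecole Norm. Sup.} (4) 4 (1971), 181--192.

\bibitem{Nor} M.~V.~Nori, On subgroups of $GL_n(\FF_p)$, {\sl Invent. Math.} 88 (1987), 257--275.

\bibitem{ST} N.~Salter and B.~Tshishiku, Arithmeticity of the monodromy of some Kodaira fibrations, {\sl Compos. Math.} 156 (2020), 114--157.

\bibitem{Str} M.~Streit, Field of definition and Galois orbits for the Macbeath--Hurwitz curves, {\sl Arch. Math.} 74 (2000), 342--349.

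\bibitem{Vol} H.~V\"olklein, {\sl Groups as Galois Groups}, Cambridge University Press, 1996.

\bibitem{Wei} B.~Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups, {\sl Ann. of Math.} (2) 120 (1984), 271--315.

\bibitem{Xia} G.~Xiao, Bound of automorphisms of surfaces of general type II, {\sl J. Algebraic Geom.} 4 (1995), 701--793.

\end{thebibliography}

\end{document}
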